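# A short proof of Kwak's regularity bounds for smooth threefolds and fourfolds

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

Throughout, $X\subset\mathbb P^r$ is a smooth, irreducible, non-degenerate complex projective variety of dimension $n\ge1$, degree $d$ and codimension $e=r-n\ge 1$. A coherent sheaf $G$ on a projective space is *$m$-regular* if $H^i(G(m-i))=0$ for all $i\ge1$. We write $\operatorname{reg}(X)$ for the least $m$ such that the ideal sheaf $\mathcal I_X$ is $m$-regular. This number bounds the degrees of the equations of $X$, and the following estimate for it is expected.

**Regularity conjecture** ([EG], [GLP]). $\operatorname{reg}(X)\le d-e+1$.

This note gives a short, self-contained proof of the following result of Kwak [Kw].

**Theorem.**

*(i) If $n=3$, then $\operatorname{reg}(X)\le d-e+2$.*

*(ii) If $n=4$, then $\operatorname{reg}(X)\le d-e+5$.*

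We prove both parts at once, in the slightly stronger form
$$\operatorname{reg}(X)\le d-e+1+\tfrac12(n-1)(n-2)\qquad(n\le5).\tag{$*$}$$

The difficult input in earlier proofs is a bound on the fibers of a generic projection $X\to\mathbb P^{n+1}$. Here that bound comes from a single determinant. We differentiate the $n+1$ equations of a fiber with respect to their coefficients. The Jacobian determinant vanishes on the fiber, because locally $n$ equations suffice. Over a point of codimension $c$, the same determinant is the characteristic polynomial of a $c\times c$ matrix, evaluated at a coordinate on the fiber. So the fiber has length at most $c$.

The proof uses no stable maps, secant lemmas or deformation theory. It never asks whether a fiber is reduced or how its points are placed, so there are no cases to distinguish. Its relation to earlier work is as follows.

**0.1 Curves and surfaces.** The conjecture was proved for curves in [GLP] and for smooth surfaces by Lazarsfeld [L1]. Section 2 reproduces Lazarsfeld's argument, in the generality due to Greenberg (see [Kw, §2]).

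**0.2 Threefolds and fourfolds.** Kwak takes the structure of the fibers from Mather's theory [Ma], noting that in low dimension other results, such as Ran's secant lemma [R1], can be used instead. He then examines the fibers containing four collinear points. The bound $(*)$ is due to Chiantini, Chiarli and Greco [CCG], for varieties with a "good" general projection. Its constant corresponds to using one auxiliary form in each degree. In §3 we choose these forms by Forster's classical argument [F], and claim no novelty for that step.

**0.3 Fibers of projections.** The closest work is that of Beheshti and Eisenbud [BE1], [BE2]. They recover Mather-type bounds from modules of obstructions to deforming a linear section of $X$. For families of lines, estimating the length of a secant by the degree of a Jacobian is the classical idea of foci; compare [R1] and [NP, §2]. The contribution of this note is the proof of Theorem 1.3, which applies that idea directly to an arbitrary fiber over an arbitrary scheme-theoretic point. It bounds the lengths of the fibers and the dimensions of all the multiple-point loci in one computation.

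**0.4 Higher dimensions.** The determinant also gives information when Mather's length bound fails. This is explained in Remark 3.2, which is not needed for the Theorem.

## §1. Background on regularity and generic projections

We begin with a standard fact.

**Proposition 1.1.** *On a projective space over a field of characteristic zero, the exterior powers of a $0$-regular vector bundle $G$ are $0$-regular.*

*Proof.* The bundle $G$ has a resolution whose $p$-th term is a sum of copies of $\mathcal O(-p)$ [L2, §1.8]. Tensor it with a $0$-regular bundle $G'$. Since $H^{i+p}(G'(-i-p))=0$ for $i\ge1$ and $p\ge0$, the bundle $G\otimes G'$ is $0$-regular. Hence so are the tensor powers of $G$ and their direct summands. ∎

Let $x_0,\dots,x_r$ be the coordinates on $\mathbb P^r$. Take indeterminates $a_{ij}$, and put
$$k=\mathbb C(a_{ij}),\qquad y_i=\sum_{j=0}^r a_{ij}x_j\quad(0\le i\le n+1).$$
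Cohomology commutes with field extension, so we may compute $\operatorname{reg}(X)$ on $X_k$.

**Lemma 1.2.** *The $y_i$ define a finite morphism $\pi:X_k\to\mathbb P^{n+1}_k$. If $n\le5$, its geometric fibers are curvilinear, that is, their tangent spaces have dimension at most $1$.*

*Proof.* Fix $x\in X$, and let $T_x\subset\mathbb C^{r+1}$ be the $(n+1)$-dimensional affine tangent space. Among linear maps $a:\mathbb C^{r+1}\to\mathbb C^{n+2}$, the condition $a(x)=0$ has codimension $n+2$. The rank condition $\dim(T_x\cap\ker a)\ge2$ has codimension $2\cdot3=6$.

As $x$ varies in $X$, the first condition sweeps out a proper closed subset of the space of maps. So does the second if $n\le5$. The generic point $(a_{ij})$ avoids such subsets. Thus $\pi$ is a morphism, and it is finite because $\pi^*\mathcal O(1)$ is ample. The tangent space to the fiber at $x$ is isomorphic to $T_x\cap\ker a$, which gives the last claim. ∎

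Put $\mathcal F=\pi_*\mathcal O_{X_k}$. From now on, points $q\in\mathbb P^{n+1}_k$ need not be closed. We write $\dim q$ for the dimension of the closure of $q$, which is the transcendence degree of the residue field $k(q)$ over $k$. The coordinate ring of the fiber over $q$ is $A_q=\mathcal F\otimes k(q)$.

**Theorem 1.3.** *If $n\le 5$, then $\dim_{k(q)}A_q\le n+1-\dim q$ for every $q\in\mathbb P^{n+1}_k$.*

*Proof.* Put $c=n+1-\dim q$. We may assume that the fiber is nonempty, so $c\ge1$. After permuting the $y_i$, we have $q=(1:b_1:\dots:b_{n+1})$, where $b_{c+1},\dots,b_{n+1}$ is a transcendence basis of $k(q)$ over $k$. Let $K$ be an algebraic closure of $k(q)$, let $S$ be the homogeneous coordinate ring of $X$ over $\mathbb C$, and set
$$R=(K\otimes_{\mathbb C}S)/(y_0-1),\qquad f_i=y_i-b_i,\qquad I=(f_1,\dots,f_{n+1})\subset R .$$
Then $\operatorname{Spec}R$ is an affine chart of $X_K$, and $R/I=A_q\otimes_{k(q)} K$ is the ring of the geometric fiber $Z$. The curvilinearity of $Z$ has two consequences.

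**(a)** *The $K$-algebra $R/I$ is generated by one linear form $t=\sum t_jx_j$ with $t_j\in K$.*

Indeed, a general $t$ separates the points of $Z$ and is nonconstant along its finitely many tangent lines. So it embeds $Z$ in $\mathbb A^1_K$.

**(b)** *For any derivations $D_1,\dots,D_{n+1}$ of $R$, we have $\det(D_lf_i)\in I$.*

This can be checked in the local ring of $R$ at a point of $Z$. There $I$ contains $n-1$ members of a regular system of parameters, and the quotient by these is a discrete valuation ring. So $I$ has $n$ local generators $u_1,\dots,u_n$. Writing $f_i=\sum_\nu h_{\nu i}u_\nu$, we get
$$D_lf_i\equiv\sum_{\nu=1}^n (D_lu_\nu)\,h_{\nu i}\pmod I .$$
A product of an $(n+1)\times n$ matrix and an $n\times(n+1)$ matrix has determinant zero, which proves (b).

We now choose the derivations. The $a_{ij}$, together with $b_{c+1},\dots,b_{n+1}$, form a transcendence basis of $K$ over $\mathbb C$. In characteristic zero, a $\mathbb C$-derivation $K\to K$ can be prescribed arbitrarily on such a basis. Define $D_l$ by
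$$D_la_{lj}=t_j\ \text{ for all }j\quad\text{if }1\le l\le c,\qquad\qquad D_lb_l=-1\quad\text{if }c<l\le n+1,$$
and let $D_l$ vanish on all other members of the basis. Let $D_l$ act on $K\otimes S$ through the first factor. Since $D_ly_0=0$, it induces a derivation of $R$.

For $i>c$ and every $l$ we have $D_lf_i=\delta_{li}$. For $i,l\le c$ we have $D_lf_i=\delta_{li}\,t-D_lb_i$. Therefore
$$\det(D_lf_i)=\det(t\cdot\mathrm{Id}_c-M),\qquad M=(D_lb_i)_{1\le l,i\le c},\tag{1.1}$$
and the entries of $M$ lie in $K$. By (b), the class of $t$ in $R/I$ satisfies a monic equation of degree $c$ over $K$. By (a), $\dim_KR/I\le c$. ∎

## §2. Lazarsfeld's vector bundle

In this section $n$ is arbitrary. A form $g\in k[x_0,\dots,x_r]$ of degree $j$ gives a section of $\mathcal F(j)$, and hence a map $\mathcal O(-j)\to\mathcal F$ on $\mathbb P^{n+1}_k$. We say that a collection of forms *generates* $\mathcal F$ if the sum of these maps is surjective. Complete $y_0,\dots,y_{n+1}$ to a basis of the linear forms by adding $z_1,\dots,z_{e-1}$.

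**Proposition 2.1** (Lazarsfeld, Greenberg). *Suppose that $\mathcal F$ is generated by $1,z_1,\dots,z_{e-1}$ together with forms of degrees $m_1,\dots,m_s\ge2$. Then*
$$\operatorname{reg}(X)\le m:=d-e+1+\sum_{i=1}^s(m_i-2).$$

*Proof.* We have an exact sequence
$$0\to E\to B\to\mathcal F\to0,\qquad B=\mathcal O\oplus\mathcal O(-1)^{e-1}\oplus\bigoplus_i\mathcal O(-m_i).$$
Since $X$ is smooth and $\pi$ is finite, $\mathcal F$ is Cohen–Macaulay of codimension one. By the Auslander–Buchsbaum formula, $E$ is locally free, say of rank $\rho$. For every $p$ we have $H^i(\mathcal F(p))=H^i(\mathcal O_{X_k}(p))$ for all $i$, and $H^i(B(p))=0$ for $1\le i\le n$.

We claim that $H^j(E(1-j))=0$ for $0\le j\le n$.

- For $j=0$: the space $H^0(B(1))$ is the space of linear forms. It injects into $H^0(\mathcal O_{X_k}(1))$ because $X$ is non-degenerate.
- For $j=1$: the map $H^0(B)\to H^0(\mathcal O_{X_k})=k$ is onto.
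- For $2\le j\le n$: the group is $H^{j-1}(\mathcal O_{X_k}(1-j))$, which is zero by Kodaira vanishing.

Put $G=E^*(-2)$. By Serre duality, $H^i(G(-i))$ is dual to $H^j(E(1-j))$ with $j=n+1-i$. So $G$ is $0$-regular. The torsion sheaf $\mathcal F(2)$ has first Chern class $d$, and hence
$$c_1(G)=d-c_1(B(2))=d-(e+1)+\sum_i(m_i-2)=m-2 .$$
Thus $E(m)\cong G^*\otimes\det G\cong\Lambda^{\rho-1}G$, which is $0$-regular by Proposition 1.1.

In particular $H^1(E(m-1))=0$. So every section of $\mathcal O_{X_k}(m-1)$ comes from $B(m-1)$, and is therefore the restriction of a form. This says that $H^1(\mathcal I_X(m-1))=0$.

For $1\le i\le n$, the group $H^i(\mathcal O_{X_k}(m-1-i))$ injects into $H^{i+1}(E(m-1-i))=0$. It also vanishes for $i>n$. Since $d>e$, we have $m\ge0$, so $H^{i+1}(\mathcal O_{\mathbb P^r}(m-1-i))=0$. Hence $H^{i+1}(\mathcal I_X(m-1-i))=0$ for all $i\ge1$. ∎

## §3. Castelnuovo regularity in dimensions 3 and 4

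It remains to find generators of $\mathcal F$. One form in each degree up to $n$ is enough.

**Lemma 3.1.** *If $n\le5$, then $\mathcal F$ is generated by forms $g_0=1,g_1,\dots,g_n$ with $\deg g_j=j$.*

*Proof.* For each point $q$, choose one of the $y_i$ that does not vanish at $q$, and evaluate forms in $A_q$ by setting it equal to $1$. Let $V_j(q)\subset A_q$ be the $k(q)$-span of the forms of degree $j$. These spaces increase with $j$, their union is $A_q$, and $V_{j+1}(q)=V_1(q)V_j(q)$. Hence
$$V_{j-1}(q)=V_j(q)\ \Longrightarrow\ V_j(q)=A_q.\tag{3.1}$$

Given $g_0,\dots,g_j$, let $W_j(q)\subset V_j(q)$ be their span, and let $\mu_j(q)=\dim A_q/W_j(q)$. This is the fiber dimension of the cokernel of $\bigoplus_{i\le j}\mathcal O(-i)\to\mathcal F$, so it is upper semicontinuous in $q$. We choose the $g_j$ inductively so that
$$\mu_j(q)+\dim q\le n-j\qquad\text{whenever }\mu_j(q)>0.\tag{3.2}$$
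For $j=0$ this follows from Theorem 1.3.

Suppose that (3.2) holds for $j-1$. Call $q$ *critical* if $\mu_{j-1}(q)>0$ and equality holds. For $i\ge1$, the closed set $\{\mu_{j-1}\ge i\}$ has dimension at most $n-j+1-i$. A critical point with $\mu_{j-1}(q)=i$ is therefore the generic point of one of its components. So there are only finitely many critical points.

At a critical point, $W_{j-1}(q)$ does not contain $V_j(q)$. Otherwise $W_{j-1}(q)=V_{j-1}(q)=V_j(q)$, and (3.1) would give $\mu_{j-1}(q)=0$. Thus the forms of degree $j$ whose value lies in $W_{j-1}(q)$ make up a proper $k$-subspace. As $k$ is infinite, we can choose $g_j$ outside these finitely many subspaces. Then $\mu_j=\mu_{j-1}-1$ at the critical points, and $\mu_j\le\mu_{j-1}$ everywhere. This proves (3.2) for $j$.

For $j=n$, (3.2) forces $\mu_n(q)=0$ for all $q$, and Nakayama's lemma finishes the proof. ∎

*Proof of the Theorem.* Let $n\le5$, and take $g_0,\dots,g_n$ as in Lemma 3.1. The form $g_1$ is a linear combination of the $y_i$ and the $z_i$. So $\mathcal F$ is also generated by $1,z_1,\dots,z_{e-1},g_2,\dots,g_n$. Proposition 2.1 gives
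$$\operatorname{reg}(X)\le d-e+1+\sum_{j=2}^n(j-2),$$
which is $(*)$. The right side is $d-e+2$ for $n=3$, and $d-e+4\le d-e+5$ for $n=4$. ∎

**Remark 3.2 (arbitrary dimension).** Statement (b) in the proof of Theorem 1.3 holds without curvilinearity. For Jacobians of holomorphic germs, a containment of this kind is proved in [H]. The argument below is the usual functoriality of the Atiyah class.

Localize $R$ at a point of $Z$. Let $(L,\kappa)$ be the Koszul complex of the $f_i$. Let $(P,\partial)$ be a finite free resolution of $R/I$ with $P_0=R$ and $P_{n+1}=0$, and let $\phi:L\to P$ be a chain map with $\phi_0=1$. Choose bases, the standard one for $L$, and apply derivations to matrices entrywise. Then $D_l\partial$ anticommutes with $\partial$, $D_l\kappa$ anticommutes with $\kappa$, and
$$(D_l\partial)\phi-\phi(D_l\kappa)=(D_l\phi)\kappa-\partial(D_l\phi).$$
Telescoping gives maps $h,h'$ such that
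$$(D_1\partial)\cdots(D_{n+1}\partial)\,\phi-\phi\,(D_1\kappa)\cdots(D_{n+1}\kappa)=h\kappa+\partial h' .$$
As a map $L_{n+1}\to P_0$, the left side is $\pm\det(D_lf_i)$ and the right side lies in $I$. This proves (b).

So for every $n$, formula (1.1) shows that every linear form $t$ satisfies a monic equation of degree $n+1$ on $Z$. The powers $t^{n+1}$ span the forms of degree $n+1$, and (3.1) then gives $V_n(q)=A_q$. In other words, all fibers of $\pi$ are $(n+1)$-regular, as predicted for projections to $\mathbb P^{n+1}$ by [BE1, Conjecture 1.3].

The same equations show that $Z$ has at most $n+1$ points, and that $t^{n+1}=0$ in $\mathcal O_{Z,p}$ whenever $t(p)=0$. By polarization, $\mathfrak m_p^{n+1}=0$ in $\mathcal O_{Z,p}$. So $Z$ has length at most $(n+1)\binom{2n}{n}$; see [R2] for finer length bounds by other methods. Put $N=(n+1)\binom{2n}{n}+n$. The induction of Lemma 3.1, run with forms all of degree $n$, starts from $\mu_0(q)+\dim q\le N$ and ends after $N$ steps. Proposition 2.1 then gives $\operatorname{reg}(X)\le d-e+1+(n-2)N$ for every $n\ge2$.
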